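\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Do Carmo's problem in positive Ricci curvature]{Do Carmo's problem for CMC hypersurfaces in manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ we construct a closed simply connected $(n+1)$-manifold of positive Ricci curvature that admits complete noncompact stable immersed hypersurfaces of every sufficiently small constant mean curvature, including zero. Do Carmo's question under a Ricci curvature assumption therefore has a positive answer in ambient dimension three and in no higher dimension. In a closed four-manifold of positive Ricci curvature we also show that every such hypersurface with finite first Betti number has a Cantor set of ends, as our examples do.
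\end{abstract}

\maketitle

\section{Introduction}

Bernstein's theorem says that an entire minimal graph in $\R^3$ is a plane, and S.~S.~Chern \cite{Chern} proved that an entire graph of constant mean curvature (CMC) in $\R^{n+1}$ has zero mean curvature. Graphs are stable, and both statements have since been studied with stability as the only hypothesis. For minimal hypersurfaces this is the \emph{stable Bernstein problem}. A complete two-sided stable minimal hypersurface in $\R^{n+1}$ is now known to be flat for all $n\leq 6$. The case $n=2$ is due to D.~Fischer-Colbrie and R.~Schoen \cite{FCS}, M.~do Carmo and C.~K.~Peng \cite{dCP}, and A.~Pogorelov \cite{Pog}. The cases $n=3,4,5,6$ were settled, in this order, by O.~Chodosh and C.~Li \cite{CL}, by Chodosh, Li, P.~Minter and D.~Stryker \cite{CLMS}, by L.~Mazet \cite{Mazet}, and by H.~Hong, H.~Li and G.~Wang \cite{HLW}.

Let $M^n\to (X^{n+1},g)$ be a connected two-sided immersed hypersurface with unit normal $\nu$, second fundamental form $A$ and constant mean curvature $H=\tr A$. Its second variation form and Jacobi operator are
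\[
Q(f)=\int_M|\nabla f|^2-\big(|A|^2+\Ric_X(\nu,\nu)\big)f^2,
\qquad J=\Delta_M+|A|^2+\Ric_X(\nu,\nu).
\]
We call $M$ \emph{strongly stable} if $Q\geq 0$ on $C_c^\infty(M)$, and \emph{weakly stable} if $Q\geq0$ on the functions in $C_c^\infty(M)$ of integral zero. The \emph{index} is the largest dimension of a subspace on which $Q$ is negative definite.

In 1989 do Carmo \cite{dC} asked whether a complete noncompact CMC hypersurface of $\R^{n+1}$ that is stable, or just of finite index, has to be minimal. This holds for $n=2$ by A.~da Silveira \cite{dS} and F.~L\'opez and A.~Ros \cite{LR}, and for $n=3,4$ by X.~Cheng \cite{Cheng} and M.~Elbert, B.~Nelli and H.~Rosenberg \cite{ENR}. J.~Chen, Hong and Li \cite{CHL} proved it for $n=5$, I.~Miranda \cite{Miranda} gave a second proof, and Z.~Wang \cite{Wang} reached $n=6$. G.~Niu \cite{Niu} settled the properly embedded case in all dimensions. The analogous statement in hyperbolic space is false, by F.~Gaia, R.~Mazzeo and Miranda \cite{GMM}.

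The ambient curvature enters $Q$ only through the Ricci tensor, so a Ricci bound is the natural hypothesis for the Riemannian form of the problem. If $\Ric_X>0$, then $Q(1)<0$ on every closed $M$, as J.~Simons \cite{Simons} observed. In a closed three-manifold with $\Ric_X>0$ the same obstruction persists without compactness: every complete two-sided CMC surface of finite index is compact, and so none is strongly stable \cite{FCS,SY,FC,LR}. The higher-dimensional theorems all assume more than a Ricci bound. Those of \cite{Cheng,ENR,Miranda} on CMC hypersurfaces, and those of Chodosh, Li and Stryker \cite{CLS} and G.~Catino, P.~Mastrolia and A.~Roncoroni \cite{CMR} on minimal hypersurfaces, use the sectional curvature. Y.~Shen and R.~Ye \cite{ShenYe} use the bi-Ricci curvature. The theorem of \cite{CHL} on the finiteness of the number of ends also assumes nonnegative sectional curvature, and its authors ask which weaker conditions would do. There are stable minimal hypersurfaces in complete positively curved metrics on $\R^4$ \cite{CLS,HW}, but by Myers' theorem the Ricci curvature of those metrics is not bounded away from zero.

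The purpose of this paper is to decide the Ricci version of the problem in every dimension $n\geq3$.

\begin{theorem}\label{main}
Let $n\geq 3$. There are a metric of positive Ricci curvature on the closed manifold
\[
X^{n+1}=(\Sp^2\times \Sp^{n-1})\,\#\,(\Sp^2\times\Sp^{n-1})
\]
and a number $H_0>0$ with the following property. For every $H\in[-H_0,H_0]$ there is a complete, noncompact, two-sided, strongly stable immersion $M^n\to X$ of constant mean curvature $H$. The hypersurface $M$ is simply connected, has bounded second fundamental form, and its ends form a Cantor set.

The same holds for every metric sufficiently close to this one in the $C^4$ topology. For the metric itself and $H=0$, the immersion is totally geodesic.
\end{theorem}

After rescaling, one can have $\Ric_X\geq1$ with $H_0$ as large as desired. So no combination of a lower Ricci bound and a lower bound for $|H|$ forces a stable hypersurface to be compact, or to have finitely many ends, once $n\geq3$. We know of no earlier example, minimal or not, in a closed four-manifold of positive Ricci curvature. The hypersurfaces in Theorem \ref{main} are infinite coverings of closed embedded ones, and the ambient sectional curvature changes sign. The theorem says nothing about the Euclidean question for large $n$.

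In dimension four, topology of this kind cannot be avoided.

\begin{theorem}\label{ends}
Let $X^4$ be closed with $\Ric_X>0$, and let $M^3\to X$ be a complete, noncompact, two-sided CMC immersion of finite index. If $b_1(M)<\infty$, then the ends of $M$ form a Cantor set.
\end{theorem}

Thus, in such an $X$, a complete two-sided CMC hypersurface of finite index and finite topology is compact. The assumption on $b_1$ is needed, since Remark \ref{oneend} gives stable examples with one end.

The proof of Theorem \ref{main} has three steps. We first write down a metric of positive Ricci curvature that has a totally geodesic hypersurface $\Sigma$ with positive scalar curvature and free fundamental group. This is an explicit form of the surgery used by J.-P.~Sha and D.~Yang \cite{ShaYang} and by M.~Anderson \cite{Anderson}. We then deform the metric near $\Sigma$ so that $\Ric_X(\nu,\nu)$ becomes as small as we like, while the induced metric is unchanged and the Ricci curvature stays positive. Positivity of the scalar curvature of $\Sigma$ is exactly what leaves room for this. The cutoff used in this step is the one behind the local flexibility lemma of M.~Gromov, in the form proved by C.~B\"ar and B.~Hanke \cite{BH}. Finally we pass to the universal cover of $\Sigma$, whose spectral gap is positive and was fixed before the deformation. Gaining stability on a nonamenable cover is a classical device that rests on the work of R.~Brooks \cite{Brooks}; compare also the examples in \cite{CLS,GMM}.

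The same construction gives closed hypersurfaces with unexpected properties.

\begin{corollary}\label{closed}
Let $n\geq3$.
\begin{enumerate}
\item For the metrics of Theorem \ref{main} and every $|H|\leq H_0$, there are closed connected two-sided immersed hypersurfaces $M_j\to X$ of constant mean curvature $H$ that are weakly stable and have index one, while $|M_j|\to\infty$ and $b_1(M_j)\to\infty$.
\item For every $k\geq2$ there is a closed $(n+1)$-manifold of positive Ricci curvature containing an embedded two-sided totally geodesic hypersurface of index one with $b_1=k$.
\end{enumerate}
\end{corollary}

A conjecture of Schoen, F.~Marques and A.~Neves predicts that in a closed manifold of positive Ricci curvature the index of a closed embedded minimal hypersurface is at least a constant times $b_1$; see \cite{ACS}. In the round sphere A.~Savo \cite{Savo} proved this for all immersions. Corollary \ref{closed} shows that for $n\geq 3$ the conjecture does not extend to immersions, and that its constant cannot depend on the dimension alone.

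Section \ref{sec2} contains the proof of Theorem \ref{ends}. The ambient metric is constructed in Section \ref{sec3}, and Theorem \ref{main} and Corollary \ref{closed} are proved in Section \ref{sec4}. The Appendix supplies the Poincar\'e inequality on coverings that is used there.

\section{Finite index excludes isolated ends in dimension four}\label{sec2}

This section follows the method of \cite{CLS} and of Hong \cite{Hong}. It uses two known results. The first is a curvature estimate that comes from the stable Bernstein theorem in $\R^4$.

\begin{lemma}[{\cite[Theorem F]{Miranda}}]\label{curv}
Let $X^4$ be closed. There is a constant $C$ such that every compact, connected, two-sided, strongly stable CMC hypersurface $D\to X$ with nonempty boundary satisfies
\[
|A|(p)\min\{1,\dist_D(p,\partial D)\}\leq C\qquad\text{for all }p\in D.
\]
\end{lemma}

The second is the diameter estimate for $\mu$-bubbles.

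\begin{lemma}[{\cite[Lemma 6.1]{CLan}}]\label{bubble}
For every $\lambda>0$ there is $d=d(\lambda)$ with the following property. Let $N^3$ be a complete noncompact manifold with compact boundary such that
\begin{equation}\label{specscal}
\int_N|\nabla f|^2+\tfrac12\Scal_N f^2\geq\lambda\int_Nf^2
\end{equation}
for all $f$ with compact support in the interior. Then $\partial N$ has a compact neighborhood $\Omega\subset N$ with smooth boundary such that every component of $\partial\Omega\setminus\partial N$ has diameter at most $d$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ends}]
The space of ends of $M$ is nonempty, compact, metrizable and totally disconnected. It is therefore enough to show that no end is isolated. Suppose that one is.

A hypersurface of finite index is strongly stable outside a compact set \cite{FC}. Hence we can exhaust $M$ by connected compact smooth domains $K_1\Subset K_2\Subset\cdots$ so that $M\setminus K_1$ is strongly stable and has a component $E$ with exactly one end. By Lemma \ref{curv}, $|A|$ is bounded on $M$. By the Gauss equation, $\Ric_M$ is then bounded from below. The traced Gauss equation
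\[
|A|^2+\Ric_X(\nu,\nu)=\tfrac12\big(\Scal_X-\Scal_M+|A|^2+H^2\big)
\]
shows that \eqref{specscal} holds on $M\setminus K_1$ with $\lambda=\frac12\min\Scal_X>0$.

For $j\geq2$ let $N_j$ be the closure of the unbounded component of $E\setminus K_j$, and let $\Omega_j\subset N_j$ be given by Lemma \ref{bubble}. Let $G_j$ be the unbounded component of $N_j\setminus\Omega_j$, let $C_j$ be the component of $M\setminus G_j$ that contains $K_j$, and put $F_j=M\setminus C_j$. Every other component of $M\setminus G_j$ is adjacent to $G_j$, so $F_j$ is connected. Since $M\setminus \operatorname{int} N_j$ is connected and contains $K_j$, we have $G_j\subset F_j\subset N_j$. In particular $E\setminus F_j$ is relatively compact. The common boundary of $C_j$ and $F_j$ consists of components of $\partial\Omega_j\setminus\partial N_j$, each of diameter at most $d$.

We claim that $\partial F_j$ is connected for infinitely many $j$. If not, for each large $j$ choose a component $S_j$ of $\partial F_j$. As $C_j$ and $F_j$ are connected and $\partial F_j$ has another component, there is a loop $c_j$ that crosses $S_j$ exactly once. The surfaces $S_j$ leave every compact set, so after passing to a subsequence $c_i\cap S_j=\emptyset$ for $i<j$. Each $S_j$ is closed and two-sided, and the matrix of intersection numbers $c_i\cdot S_j$ is triangular with diagonal entries $\pm1$. The classes $[c_j]\in H_1(M;\R)$ are thus linearly independent, contrary to $b_1(M)<\infty$. This proves the claim.

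Take $j$ with $\partial F_j$ connected. The $1$-neighborhood $T_j$ of $\partial F_j$ lies in a ball of radius $d+1$. By the Bishop--Gromov theorem, $|T_j|\leq C$ with $C$ independent of $j$. Fix a smooth function $0\leq\zeta\leq1$ supported in $E$ and equal to $1$ on $E\setminus K_2$, and set
\[
f_j=\zeta\,\min\{1,\dist(\cdot,F_j)\}.
\]
This is a Lipschitz function with compact support in $E$, and $|\nabla f_j|\leq|\nabla\zeta|+\mathbf 1_{T_j}$. If $\Ric_X\geq\kappa>0$, stability gives
\[
\kappa\int_Mf_j^2\leq\int_M|\nabla f_j|^2\leq 2\int_M|\nabla\zeta|^2+2C.
\]
Since $f_j\to\zeta$ pointwise, Fatou's lemma shows that $E$ has finite volume. On the other hand, $X$ is closed and $|A|$ is bounded, so the unit balls of $M$ have volume bounded from below. The unbounded set $E$ contains infinitely many disjoint unit balls. This is a contradiction.
\end{proof}

\section{Warped metric and construction of the totally geodesic hypersurface}\label{sec3}

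Throughout this section $n\geq3$ and $k\geq2$. Let $g_0$ be the round metric of $\Sp^n$ and $\Delta_0$ its Laplacian. Choose distinct points $p_0,\dots,p_k\in\Sp^n$ and $\rho\in(0,\pi/8)$ so that the balls $B_{3\rho}(p_i)$ are disjoint. Write $r$ for the distance to $\{p_0,\dots,p_k\}$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\rho]$, $\chi>0$ on $[0,2\rho)$ and $\chi=0$ on $[2\rho,\infty)$.

\begin{lemma}\label{subharm}
There is a smooth function $w$ on $\{r>0\}$ such that $\Delta_0w>0$ everywhere and $w=\sin^{2-n}r$ on $\{0<r\leq\rho\}$.
\end{lemma}

\begin{proof}
Let $w_1=w_1(r)$ be equal to $\sin^{2-n}r$ for $r\leq\rho$ and satisfy
\[
w_1'=-(n-2)\,\chi(r)\,\frac{\cos r}{\sin^{n-1}r}.
\]
It is constant for $r\geq2\rho$, so it is smooth on $\{r>0\}$. We have
\[
\Delta_0w_1=(n-2)\,\frac{\chi\sin r-\chi'\cos r}{\sin^{n-1}r},
\]
which is positive for $r<2\rho$ and zero for $r\geq2\rho$.

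Next solve $\Delta_0\phi_0=1-\xi$ on $\Sp^n$, where $\xi$ is smooth, is supported in $B_\rho(p_0)$, and has average $1$. Multiplying $\phi_0$ by a cutoff, we get a smooth function $\phi$ with $\phi=0$ on $\{r\leq\rho\}$ and $\Delta_0\phi=1$ on $\{r\geq3\rho/2\}$. On the compact set $\{\rho\leq r\leq3\rho/2\}$ the function $\Delta_0w_1$ has a positive minimum. Hence $w=w_1+\delta\phi$ works for small $\delta>0$.
\end{proof}

Let $\mu>0$ be small, and define $r_0\in(0,\rho)$ by $\sin^{n-2}r_0=\mu$. Put
\[
P=\{r\geq r_0\}\subset\Sp^n,\qquad W=1-\mu w.
\]
Thus $P$ is a sphere with $k+1$ open balls removed. We denote its boundary components by $\partial_0P,\dots,\partial_kP$. For small $\mu$ the function $W$ is positive in the interior of $P$ and vanishes on $\partial P$. On $\{r_0\leq r\leq\rho\}$ it depends on $r$ only, and
\begin{equation}\label{Wprime}
\begin{aligned}
W'&=(n-2)(1-W)\cot r,\\
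W''&=-(n-2)(1-W)\big((n-1)\cot^2r+1\big).
\end{aligned}
\end{equation}
On $\operatorname{int}P$ and on $\operatorname{int}P\times\R/2\pi\mathbb Z$ we define the metrics
\begin{equation}\label{metric}
\sigma=g_0+\chi(r)\Big(\frac1W-1\Big)dr^2,\qquad g=\sigma+c^2W\,d\theta^2,\qquad c=\frac{2}{W'(r_0)}.
\end{equation}
Let $X_k$ be the space obtained from $P\times\R/2\pi\mathbb Z$ by collapsing each circle over $\partial P$ to a point.

\begin{proposition}\label{base}
For small $\mu$, the metric $g$ extends to a smooth metric of positive Ricci curvature on
\[
X_k\cong\#_k(\Sp^2\times\Sp^{n-1}).
\]
The reflection $\theta\mapsto-\theta$ is an isometry. Its fixed set
\[
\Sigma\cong\#_k(\Sp^1\times\Sp^{n-1})
\]
is an embedded, separating, totally geodesic hypersurface with $\Scal_\Sigma>0$. It is the union of two copies $P_+=\{\theta=0\}$ and $P_-=\{\theta=\pi\}$ of $P$, glued along their boundaries, and the induced metric on each copy is $\sigma$.
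\end{proposition}

\begin{proof}
\textbf{Step 1: smoothness and topology.} On each component of $\{r_0<r\leq\rho\}$,
\[
g=\frac{dr^2}{W}+c^2W\,d\theta^2+\sin^2r\;g_{\Sp^{n-1}}.
\]
Since $W'>0$ there and at $r_0$, we can use $\tau=\sqrt W$ as a coordinate, and $r$ is a smooth function of $\tau^2$. Then
\[
\frac{dr^2}{W}+c^2W\,d\theta^2=c^2(d\tau^2+\tau^2d\theta^2)+\Big(\frac4{W'(r)^2}-c^2\Big)d\tau^2 .
\]
By the choice of $c$, the last bracket is $\tau^2$ times a smooth function of $\tau^2$. In the coordinates $(x,y)=(\tau\cos\theta,\tau\sin\theta)$ we have $\tau\,d\tau=x\,dx+y\,dy$. So $g$ extends smoothly across $\tau=0$, and the region $\{r\leq\rho\}$ of $X_k$ consists of $k+1$ copies of $D^2\times\Sp^{n-1}$.

It follows that $X_k\cong\partial(P\times D^2)$. The manifold $P$ is the boundary connected sum of $k$ copies of $\Sp^{n-1}\times D^1$, whence $X_k\cong\#_k(\Sp^{n-1}\times\Sp^2)$. The reflection acts by $y\mapsto-y$ near $\tau=0$, so it is a smooth isometry. Its fixed set is the double of $P$, that is, $\#_k(\Sp^{n-1}\times\Sp^1)$. This set is totally geodesic and separates $\{\sin\theta>0\}$ from $\{\sin\theta<0\}$.

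\medskip
\textbf{Step 2: curvature for $r\leq\rho$.} Put $V=\sqrt W$ and $f=\sin r$. Let $s$ be arclength in the radial direction, so that $d/ds=\sqrt W\,d/dr$, and denote $d/ds$ by a dot. With the abbreviation
\[
b=\tfrac12W'\cot r=\tfrac{n-2}2(1-W)\cot^2r,
\]
the identities \eqref{Wprime} give
\[
\frac{\ddot f}{f}=b-W,\qquad \frac{\dot f\dot V}{fV}=b,\qquad (n-2)\frac{1-\dot f^2}{f^2}=n-2+2b,
\]
\[
\frac{\ddot V}{V}=\frac{W''}2=-(n-1)b-\frac{n-2}{2}(1-W).
\]
The metric $g$ is a doubly warped product. Its Ricci tensor is diagonal, and its eigenvalues in the directions of the circle, of $\partial_s$ and of $\Sp^{n-1}$ are, respectively,
\begin{align*}
-\frac{\ddot V}{V}-(n-1)\frac{\dot f\dot V}{fV}&=\frac{n-2}{2}(1-W),\\
-\frac{\ddot V}{V}-(n-1)\frac{\ddot f}{f}&=\frac{n-2}{2}(1-W)+(n-1)W,\\
-\frac{\ddot f}{f}+(n-2)\frac{1-\dot f^2}{f^2}-\frac{\dot f\dot V}{fV}&=n-2+W.
\end{align*}
In the same way,
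\[
\Scal_\sigma=(n-1)\Big(-2\frac{\ddot f}{f}+(n-2)\frac{1-\dot f^2}{f^2}\Big)=(n-1)(n-2+2W).
\]
Here $0\leq W\leq1-\mu$. Therefore $\Ric_g\geq\frac{n-2}2\mu\, g$ and $\Scal_\Sigma\geq(n-1)(n-2)$ on $\{r_0<r\leq\rho\}$. By continuity these bounds also hold at $r=r_0$.

\medskip
\textbf{Step 3: curvature for $r\geq\rho$.} Let $e$ be the unit vector along the circle and let $Y$ be tangent to $P$. For the warped product \eqref{metric} we have $\Ric_g(e,Y)=0$ and
\[
\Ric_g(e,e)=-\frac{\Delta_\sigma V}{V},\qquad
\Ric_g(Y,Y)=\Ric_\sigma(Y,Y)-\frac{\nabla_\sigma^2V(Y,Y)}{V}.
\]
These expressions do not involve $c$. The compact set $\{r\geq\rho\}\subset\Sp^n$ does not depend on $\mu$. On it, $\sigma=g_0+O(\mu)$ and $V=1-\frac\mu2w+O(\mu^2)$ in the $C^2$ norm. Hence
\[
\Ric_g(e,e)=\frac\mu2\Delta_0w+O(\mu^2),\qquad \Ric_g|_{TP}=(n-1)g_0+O(\mu),
\]
and $\Scal_\sigma=n(n-1)+O(\mu)$. By Lemma \ref{subharm}, all three are positive for small $\mu$.
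\end{proof}

\begin{remark}
For the metric $g$, no covering of $\Sigma$ is strongly stable. Indeed, the circle action produces the Jacobi field $V$, which is positive inside $P_+$ and vanishes on its boundary, so every domain that properly contains a lift of $P_+$ is unstable. The next proposition has to destroy this symmetry.
\end{remark}

\begin{proposition}\label{deform}
Let $(X^{n+1},g)$ be closed with $\Ric_g>0$, and let $\Sigma\subset X$ be a closed, embedded, two-sided, totally geodesic hypersurface. Let $q\in C^\infty(\Sigma)$ satisfy
\[
q>0\qquad\text{and}\qquad q+\Scal_\Sigma>0.
\]
Then there is a smooth metric $\hat g$ on $X$ with $\Ric_{\hat g}>0$ such that $\hat g$ and $g$ induce the same metric on $\Sigma$, the hypersurface $\Sigma$ is totally geodesic for $\hat g$, and
\[
\Ric_{\hat g}(\nu,\nu)=q\quad\text{along }\Sigma.
\]
\end{proposition}

\begin{proof}
For any metric of the form $dt^2+g_t$, the Riccati, Codazzi and Gauss equations read
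\begin{equation}\label{ricci}
\begin{aligned}
\Ric(\partial_t,\partial_t)&=-\tfrac12\tr g_t''+\tfrac14|g_t'|^2,\\
\Ric(\partial_t,\cdot)|_{T\Sigma}&=\tfrac12\big(\operatorname{div}g_t'-d\tr g_t'\big),\\
\Ric|_{T\Sigma}&=\Ric_{g_t}-\tfrac12g_t''+\tfrac12\,g_t'\,g_t^{-1}g_t'-\tfrac14(\tr g_t')\,g_t'.
\end{aligned}
\end{equation}
Primes denote derivatives in $t$, and traces, norms and divergences refer to $g_t$.

Write $g=dt^2+g_t$ in Fermi coordinates about $\Sigma$, and let $g_\Sigma$ be the induced metric. Then $g_t'=0$ at $t=0$. For a symmetric $2$-tensor $R$ on $\Sigma$, define
\[
\mathcal R(R)=(\tr_{g_\Sigma}R)\,dt^2+\Ric_\Sigma+R .
\]
This depends affinely on $R$. By \eqref{ricci}, the Ricci tensor of $g$ along $\Sigma$ is $\mathcal R(R_0)$, where $R_0=-\frac12g_t''|_{t=0}$. So $\mathcal R(R_0)$ is positive definite. Now put
\[
R_1=-\Ric_\Sigma+\frac{q+\Scal_\Sigma}{n}\,g_\Sigma .
\]
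Then
\[
\mathcal R(R_1)=q\,dt^2+\frac{q+\Scal_\Sigma}{n}\,g_\Sigma
\]
is positive definite too. Hence there is $a>0$ such that
\begin{equation}\label{convex}
\mathcal R\big((1-s)R_0+sR_1\big)\geq a\,(dt^2+g_\Sigma)\qquad\text{for all }s\in[0,1].
\end{equation}

Fix a smooth $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,-2]$ and $\eta=0$ on $[-1,\infty)$. For large $L$ let
\[
\psi(t)=t^2\,\eta\Big(\frac{\log|t|}{L}\Big).
\]
This function is smooth, equals $t^2$ near $0$, and vanishes for $|t|\geq e^{-L}$. Its derivatives are
\[
\psi'=t\Big(2\eta+\frac{\eta'}L\Big),\qquad \psi''=2\eta+\frac{3\eta'}{L}+\frac{\eta''}{L^2},
\]
where $\eta,\eta',\eta''$ are evaluated at $L^{-1}\log|t|$. Define
\[
\hat g=dt^2+\hat g_t,\qquad \hat g_t=g_t-\psi(t)\,(R_1-R_0)
\]
for $|t|\leq e^{-L}$, and $\hat g=g$ elsewhere. For $|t|\leq e^{-L}$ we have, with constants independent of $L$,
\begin{align*}
\hat g_t&=g_\Sigma+O(e^{-L})&&\text{in }C^2(\Sigma),\\
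\hat g_t'&=O(e^{-L})&&\text{in }C^1(\Sigma),\\
-\tfrac12\hat g_t''&=(1-\eta)R_0+\eta R_1+O(L^{-1})&&\text{in }C^0(\Sigma).
\end{align*}
Substituting in \eqref{ricci} gives
\[
\Ric_{\hat g}=\mathcal R\big((1-\eta)R_0+\eta R_1\big)+O(L^{-1}).
\]
By \eqref{convex}, this is positive definite when $L$ is large. At $t=0$ we have exactly $\hat g_t=g_\Sigma$, $\hat g_t'=0$ and $-\frac12\hat g_t''=R_1$. So $\Sigma$ is totally geodesic, and $\Ric_{\hat g}(\nu,\nu)=\tr R_1=q$.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

Let $\Sigma=P_+\cup P_-\subset X_k$ be as in Proposition \ref{base}. We begin by describing its coverings.

Call a graph $\Gamma$ \emph{admissible} if it is connected, bipartite and $(k+1)$-regular, and its edges are colored by $0,\dots,k$ so that each color occurs once at each vertex. The graph may be infinite, and multiple edges are allowed. Take a copy $P_v$ of $P$ for each vertex $v$. For each edge $vv'$ of color $i$, glue $\partial_iP_v$ to $\partial_iP_{v'}$ by the identity. The result is a connected manifold $M_\Gamma$. Sending $P_v$ to $P_+$ or $P_-$, according to the side of the bipartition on which $v$ lies, defines a covering map
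\[
\pi_\Gamma:M_\Gamma\to\Sigma .
\]
Since $n\geq3$, both $P$ and its boundary spheres are simply connected. Hence $\pi_1(M_\Gamma)\cong\pi_1(\Gamma)$. The pieces $P_v$ are compact and connected, so $M_\Gamma$ and $\Gamma$ have the same space of ends.

Define the spectral gap of $\Gamma$ by
\[
\lambda(\Gamma)=\inf\frac{\sum_{\text{edges }vv'}(a_v-a_{v'})^2}{\sum_va_v^2}.
\]
The infimum is taken over nonzero finitely supported functions $a$ if $\Gamma$ is infinite, and over nonzero $a$ with $\sum_va_v=0$ if $\Gamma$ is finite. The following lemma is proved in the Appendix.

\begin{lemma}\label{poincare}
For every $\lambda_0>0$ there is $\Lambda>0$, depending only on $\lambda_0$ and $(\Sigma,g_\Sigma)$, such that the following holds for all admissible $\Gamma$ with $\lambda(\Gamma)\geq\lambda_0$. In the metric $\pi_\Gamma^*g_\Sigma$,
\begin{align}
\int_{M_\Gamma}|\nabla f|^2&\geq\Lambda\int_{M_\Gamma}f^2&&\text{if $\Gamma$ is infinite and $f\in C_c^\infty(M_\Gamma)$},\label{P1}\\
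\int_{M_\Gamma}|\nabla f|^2&\geq\Lambda\inf_{m\in\R}\int_{M_\Gamma}(f-m)^2&&\text{if $\Gamma$ is finite and $f\in C^\infty(M_\Gamma)$}.\label{P2}
\end{align}
Moreover, the $(k+1)$-regular tree has $\lambda\geq k+1-2\sqrt k>0$.
\end{lemma}

All our examples come from the next proposition.

\begin{proposition}\label{covers}
Let $n\geq3$, $k\geq2$ and $0<\lambda_0\leq k+1-2\sqrt k$. There are a metric $\hat g$ on $X_k$, a $C^4$ neighborhood $\mathcal U$ of $\hat g$ consisting of smooth metrics of positive Ricci curvature, and $H_0>0$ with the following property.

For $g\in\mathcal U$ and $|H|\leq H_0$ there is a two-sided embedding $\iota_{g,H}:\Sigma\to(X_k,g)$ of constant mean curvature $H$, and $\iota_{\hat g,0}$ is totally geodesic. For every admissible $\Gamma$ with $\lambda(\Gamma)\geq\lambda_0$, the immersion
\[
\iota_{g,H}\circ\pi_\Gamma:M_\Gamma\to(X_k,g)
\]
is strongly stable if $\Gamma$ is infinite. It is weakly stable and has index one if $\Gamma$ is finite.
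\end{proposition}

\begin{proof}
Take $\Lambda$ from Lemma \ref{poincare}. Since $\Scal_\Sigma>0$, we may apply Proposition \ref{deform} with the constant function $q=\Lambda/4$. Let $\hat g$ be the resulting metric. It induces the same metric $g_\Sigma$ on $\Sigma$, so \eqref{P1} and \eqref{P2} remain valid with the same $\Lambda$. The Jacobi operator of $\Sigma$ in $(X_k,\hat g)$ is
\[
J=\Delta_\Sigma+\tfrac\Lambda4 .
\]
The hypersurface $\Sigma$ itself is $M_\Gamma$ for the graph with two vertices and $k+1$ edges, whose gap is $2(k+1)\geq\lambda_0$. By \eqref{P2}, the first nonzero eigenvalue of $-\Delta_\Sigma$ is at least $\Lambda$. Therefore $J:C^{2,\alpha}(\Sigma)\to C^{0,\alpha}(\Sigma)$ is an isomorphism.

For small $u\in C^{2,\alpha}(\Sigma)$, let $\mathcal H(g,u)\in C^{0,\alpha}(\Sigma)$ be the mean curvature, with respect to $g$, of the graph $\{t=u\}$ in the Fermi coordinates of $\hat g$. The map $\mathcal H$ and its derivative in $u$ are continuous in $(g,u)\in C^4\times C^{2,\alpha}$. We have $\mathcal H(\hat g,0)=0$, and up to sign the derivative in $u$ at this point is $J$. By the implicit function theorem, for $(g,H)$ near $(\hat g,0)$ the equation $\mathcal H(g,u)=H$ has a solution $u_{g,H}$ that depends continuously on $(g,H)$, with $u_{\hat g,0}=0$. It is smooth by elliptic regularity. Let $\iota_{g,H}$ be its graph.

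As $(g,H)\to(\hat g,0)$, the induced metric $\iota_{g,H}^*g$ converges uniformly to $g_\Sigma$, and $|A|^2+\Ric_g(\nu,\nu)$ converges uniformly to $\Lambda/4$. So we can choose $\mathcal U$ and $H_0$ so that $\Ric_g>0$, that
\[
0<|A|^2+\Ric_g(\nu,\nu)\leq\tfrac\Lambda2,
\]
and that \eqref{P1} and \eqref{P2} hold for the pullback of $\iota_{g,H}^*g$ with $3\Lambda/4$ in place of $\Lambda$. The last requirement involves only the pointwise ratio of two metrics on $\Sigma$, so it is met for all $\Gamma$ at once. Consequently
\[
Q(f)\geq\frac\Lambda4\int_{M_\Gamma}f^2
\]
for all $f\in C_c^\infty(M_\Gamma)$ when $\Gamma$ is infinite, and for all $f$ of integral zero when $\Gamma$ is finite. In the finite case $Q(1)<0$, so the index is exactly one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{covers} with $k=2$ and $\lambda_0=3-2\sqrt2$, and let $\Gamma$ be the $3$-regular tree with any admissible coloring. By Lemma \ref{poincare}, $\lambda(\Gamma)\geq\lambda_0$. Hence $M=M_\Gamma$, immersed by $\iota_{g,H}\circ\pi_\Gamma$, is a two-sided strongly stable hypersurface of constant mean curvature $H$. It covers a closed hypersurface, so it is complete and has bounded second fundamental form. It is simply connected and noncompact, and its space of ends is that of the tree, a Cantor set.
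\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
By a theorem of A.~Marcus, D.~Spielman and N.~Srivastava \cite{MSS}, there are finite bipartite $3$-regular graphs $\Gamma_j$, with $V_j\to\infty$ vertices, whose adjacency matrices have second largest eigenvalue at most $2\sqrt2$. These graphs are connected and satisfy $\lambda(\Gamma_j)\geq3-2\sqrt2$. They have admissible colorings by K\"onig's edge coloring theorem. The manifold $M_j=M_{\Gamma_j}$ covers $\Sigma$ with degree $V_j/2$, and
\[
b_1(M_j)=b_1(\Gamma_j)=V_j/2+1 .
\]
So (1) follows from Proposition \ref{covers}, with the same choices as in the proof of Theorem \ref{main}. For (2), take $\iota_{\hat g,0}:\Sigma\to X_k$, which corresponds to the graph with two vertices and has $b_1(\Sigma)=k$.
\end{proof}

We close with two variations of the construction.

\begin{remark}\label{oneend}
Let $k=2$ and let $\Gamma$ be the Cayley graph of the hyperbolic triangle group
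\[
\langle s_0,s_1,s_2\mid s_i^2=(s_is_j)^4=1\ \ (i\neq j)\rangle,
\]
with edges colored by the generators. All relators have even length, so $\Gamma$ is admissible. The group acts properly and cocompactly on the hyperbolic plane. It therefore has one end and is nonamenable, and $\lambda(\Gamma)>0$ by Kesten's criterion \cite{Kesten}. Proposition \ref{covers}, with $\lambda_0=\min\{\lambda(\Gamma),3-2\sqrt2\}$, gives strongly stable hypersurfaces with one end and infinite $b_1$. Hence Theorem \ref{ends} fails without its assumption on $b_1$.
\end{remark}

\begin{remark}
Strengthening the stability assumption does not restore compactness. Given $\delta\geq1$, take $q=\Lambda/(4\delta)$ in the proof of Proposition \ref{covers}. After shrinking $\mathcal U$ and $H_0$, the hypersurfaces of Theorem \ref{main} satisfy
\[
\delta\int_M\big(|A|^2+\Ric_X(\nu,\nu)\big)f^2\leq\int_M|\nabla f|^2\qquad\text{for all }f\in C_c^\infty(M).
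\]
\end{remark}

\section{Appendix}\label{sec5}

Lemma \ref{poincare} is an instance of the comparison between coverings and graphs due to Brooks \cite{Brooks,Brooks2}. Here is a direct proof.

\begin{proof}[Proof of Lemma \ref{poincare}]
Each $P_v$ is isometric to the compact connected domain $P_+\subset\Sigma$, which has smooth boundary. Below, $C$ denotes constants that depend only on this domain. Let $a_v$ be the average of $f$ over $P_v$. The Poincar\'e inequality on $P_+$ gives
\begin{equation}\label{A1}
\int_{P_v}(f-a_v)^2\leq C\int_{P_v}|\nabla f|^2 .
\end{equation}
Let $vv'$ be an edge, and let $m$ be the average of $f$ over the corresponding boundary sphere. By \eqref{A1} and the trace inequality,
\[
(a_v-m)^2\leq C\int_{P_v}|\nabla f|^2,
\]
and the same holds for $v'$. Each vertex lies on $k+1$ edges, so summing over the edges yields
\begin{equation}\label{A2}
\sum_{\text{edges }vv'}(a_v-a_{v'})^2\leq C\int_{M_\Gamma}|\nabla f|^2 .
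\end{equation}

If $\Gamma$ is infinite and $f$ has compact support, then $a$ is finitely supported. If $\Gamma$ is finite, we subtract a constant from $f$ so that $\sum_va_v=0$. In both cases \eqref{A1}, \eqref{A2} and the definition of $\lambda(\Gamma)$ give
\[
\int_{M_\Gamma}f^2=\sum_v\int_{P_v}(f-a_v)^2+|P_+|\sum_va_v^2\leq C\Big(1+\frac1{\lambda_0}\Big)\int_{M_\Gamma}|\nabla f|^2 .
\]
This proves \eqref{P1} and \eqref{P2}.

Finally, let $\Gamma$ be the $(k+1)$-regular tree, and choose a root. For an edge from a parent $v$ to a child $v'$, use
\[
2a_va_{v'}\leq k^{-1/2}a_v^2+k^{1/2}a_{v'}^2 .
\]
When these inequalities are summed, $a_v^2$ receives the coefficient $2\sqrt k$ if $v$ is not the root, and $(k+1)/\sqrt k\leq2\sqrt k$ if it is. Therefore
\[
\sum_{\text{edges }vv'}(a_v-a_{v'})^2=(k+1)\sum_va_v^2-2\sum_{\text{edges }vv'}a_va_{v'}\geq\big(k+1-2\sqrt k\big)\sum_va_v^2 .\qedhere
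\]
\end{proof}

\end{document}
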